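\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bP}{\mathbf P}
\newcommand{\brho}{\overline{\rho}}
\newcommand{\Shat}{\check{\mathcal S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\JL}{\mathrm{JL}}
\newcommand{\Ban}{\mathrm{Ban}}
\DeclareMathOperator{\Bil}{Bil}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
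\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[The image of the $p$-adic Jacquet--Langlands correspondence]
{On the image of the $p$-adic Jacquet--Langlands correspondence for the quaternion algebra over $\Q_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Banach space representations of the unit group of the quaternion division algebra over $\Q_p$ are attached by Scholze's functor to Galois representations with generic irreducible reduction. Once the graded module of the reduction is the expected one, the only obstruction is a $p$-adic integer. This integer takes every value. We obtain uncountably many irreducible representations of minimal multiplicity, with an infinitesimal character, which the correspondence misses even after restriction to open subgroups.
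\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $p\ge5$ is a prime and $D$ is the quaternion division algebra over $\Q_p$. Coefficients are taken in a large finite extension $E/\Q_p$, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. Using the Lubin--Tate tower, Scholze \cite{Sch} defined functors $\cS^i$ from smooth representations of $\GL_2(\Q_p)$ to representations of $G_{\Q_p}\times D^\times$. They have variants $\Shat^i$ for compact modules and for Banach spaces \cite{Pas22}. Let $\rho\colon G_{\Q_p}\to\GL_2(E)$ be absolutely irreducible, and let $\Pi(\rho)$ be its image under the $p$-adic local Langlands correspondence. Liu and Wang \cite[Corollary 4.20]{LW} show that
\[
\Shat^1(\Pi(\rho))\cong\rho\boxtimes\JL(\rho)
\]
for an admissible unitary Banach space representation $\JL(\rho)$ of $D^\times$.

Much is now known about an individual $\JL(\rho)$. It has an infinitesimal character and Gelfand--Kirillov dimension at most one \cite{DPS}. Finite length was proved in many cases in \cite{DPS}, \cite{HW2} and \cite{LW}, and then in general by Ding \cite{Ding}. Under genericity assumptions, $\JL(\rho)$ and its locally analytic vectors are irreducible modulo a finite dimensional subspace (\cite{HW2}, \cite{Xiao}), and Tang \cite{Tang} computed the self-extensions of its reduction. To have a correspondence, however, one must also say which representations of $D^\times$ are of the form $\JL(\rho)$. For $\GL_2(\Q_p)$ the analogous question is answered by Pa\v{s}k\=unas \cite{Pas13}: every absolutely irreducible admissible unitary representation which is not ordinary is a $\Pi(\rho)$. For $D^\times$ we know of no earlier result of this kind. We answer the question when the reduction of $\rho$ is irreducible and generic, and find a different picture.

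Fix an absolutely irreducible $\brho\colon G_{\Q_p}\to\GL_2(\F)$ which is \emph{generic}: up to twist, its restriction to inertia is $\omega_2^{r+1}\oplus\omega_2^{p(r+1)}$ with $2\le r\le p-3$. Fix a unitary character $\zeta$ of $\Q_p^\times$ such that $\zeta\varepsilon^{-1}$ lifts $\det\brho$. Lifts of $\brho$ will always have determinant $\zeta\varepsilon^{-1}$. The graded ring of the mod $p$ Iwasawa algebra of $D^\times$ has two generators $y,z$ (see \S\ref{sec:iwasawa}). By \cite{HW2}, the dual of the reduction of $\JL(\rho)$, for a lift $\rho$ of $\brho$, has graded module
\begin{equation}\label{eq:gr}
(\chi_1\oplus\chi_2)\otimes\F[y]\ \oplus\ (\chi_1^p\oplus\chi_2^p)\otimes\F[z].
\end{equation}
Here $\chi_1,\chi_2,\chi_1^p,\chi_2^p$ are four distinct characters of $\F_{p^2}^\times$, the inverses of the quaternionic Serre weights.

Let $\Ban(\brho)$ be the set of isomorphism classes of admissible unitary $E$-Banach space representations $\Pi$ of $D^\times$ with central character $\zeta$ which contain an open bounded invariant lattice $\Theta$ such that $\gr(\Theta/\varpi)^\vee$ is isomorphic to \eqref{eq:gr}. Such a lattice is unique up to scaling (Lemma \ref{lem:lattice}), and we put $\overline\Pi=\Theta/\varpi$. These representations have multiplicity $4$, the least possible value for an infinite dimensional representation \cite[Theorem 3.10]{HW2}. Our main result is as follows.

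\begin{theorem}\label{thm:intro-1}
There is a surjective map $s\colon\Ban(\brho)\to\Z_p$ such that the following are equivalent for $\Pi\in\Ban(\brho)$:
\begin{enumerate}
\item $\Pi\cong\JL(\rho)$ for a lift $\rho\colon G_{\Q_p}\to\GL_2(E)$ of $\brho$;
\item $\overline\Pi$ is essentially self-dual, in the sense of Definition \ref{def:dual};
\item $s(\Pi)=0$.
\end{enumerate}
The lift in (1) is unique up to isomorphism. Moreover $s(\Pi)=s(\Pi')$ if and only if $\overline\Pi\cong\overline{\Pi'}$.
\end{theorem}

Thus $\JL$ is a bijection from the lifts of $\brho$ onto a set defined in terms of $D^\times$ alone. We do not assume that $\Pi$ has an infinitesimal character. We call $s(\Pi)$ the \emph{exponent} of $\Pi$.

One can make new representations out of the $\JL(\rho)$ by restricting to an open subgroup, tensoring with a finite dimensional representation and inducing back. The next theorem shows that the failure of surjectivity is not of this kind. Let $C$ be the Casimir element, normalized so that it acts on $\Sym^{k-1}E^2$ by $k^2-1$.

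\begin{theorem}\label{thm:intro-2}
For every $s\in\Z_p$ there is $\Pi_s\in\Ban(\brho)$ of exponent $s$ such that $C$ acts on the locally analytic vectors of $\Pi_s$ by $(p+1)^2s^2-1$, and such that the following hold.
\begin{enumerate}
\item If $(p+1)s\notin\Z$, then $\Pi_s$ is absolutely irreducible.
\item Suppose that $s$ lies outside a certain countable subset of $\Z_p$. Let $E'/E$ be finite, let $\rho'\colon G_{\Q_p}\to\GL_2(E')$ be absolutely irreducible, and let $W$ be a finite dimensional continuous $E'$-representation of an open subgroup $U\subset D^\times$. Then the $U$-representations $\Pi_s\otimes_EE'$ and $\JL(\rho')\otimes W$ have no non-zero subquotient in common.
\end{enumerate}
\end{theorem}

\begin{remark}
In Theorem \ref{thm:intro-2}(2) there is no condition on the reduction of $\rho'$. On the other hand, we do not prove Theorem \ref{thm:intro-1} for reducible or non-generic $\brho$, and we do not classify the representations with a given non-zero exponent.
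\end{remark}

We outline the proofs. Let $\gamma$ generate the pro-$p$ part of the unramified torus modulo the centre, and put $X=\gamma-1$. On a module with graded module \eqref{eq:gr}, the operator $X^{p^n}$ commutes with $\cO_D^\times$ more and more closely as $n$ grows. So we may conjugate the action by $X^s$ for any $s\in\Z_p$. The key step (Theorem \ref{thm:modp}) is that every such module is obtained in this way from $\JL(\brho)^\vee$, for a unique $s$. If a module $A$ were not of this form, the Euler characteristic of $\Ext^\bullet(A,\JL(\brho)^\vee)$ would be finite, and equal to the rank of a module over the Galois deformation ring. This rank is positive because $A$ is a faithful Iwasawa module. The same holds for the dual of $A$, whereas duality shows that the sum of the two Euler characteristics is at most $0$.

Duality changes the sign of $s$, so it singles out $\JL(\brho)$. We pass to characteristic zero by deformation theory, following the strategy of \cite{Pas13} and using Tang's computation of $\Ext^1$. For Theorem \ref{thm:intro-2} we take induced representations $\rho_k$ whose Hodge--Tate weights differ by $k$, and divide $\JL(\rho_k)$ by a locally algebraic subrepresentation of dimension $2k$. The quotient has exponent $k/(p+1)$, and $\Pi_s$ is a $p$-adic limit of such quotients.

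Several of the tools have predecessors. The filtration in \S\ref{ss:elem} is Tang's weighted filtration, and the non-vanishing in Lemma \ref{lem:order} goes back to \cite[Proposition 2.21]{HW2}. Tang also uses almost central $p^n$-th powers, in order to localize. Our proof of faithfulness adapts the method of \cite{AWZ} and \cite{Ard}. The twist by $X^s$ was suggested by the exponents of iterative differential modules \cite{MvdP} and by the $p$-adic interpolation of spheres in \cite{HMS}.

The plan is the following. Section \ref{sec:iwasawa} concerns the Iwasawa algebra. In \S\ref{sec:Scholze} we apply Scholze's functor to the universal deformation, and in \S\ref{sec:global} we establish the properties of this family which need global input. In \S\ref{sec:local} we construct the twists and the limits. The two theorems are proved in \S\ref{sec:main}.

\subsection{Notation}
Put $q=p^2$ and $e=(p+1)/2$. We assume that $E$ contains the unramified quadratic extension $\Q_q$ of $\Q_p$. The cyclotomic character is $\varepsilon$, and $(-)^\vee$ is the Pontryagin dual. The $p$-adic and mod $p$ local Langlands correspondences are normalized as in \cite[\S2]{LW}.

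\section{The Iwasawa algebra of $D^\times$}\label{sec:iwasawa}

\subsection{Congruence subgroups}
Write $D=\Q_q\oplus\varpi_D\Q_q$, where $\varpi_D^2=p$ and conjugation by $\varpi_D$ is the Frobenius of $\Q_q$. Let $K=\cO_D^\times$, and let $H\cong\F_q^\times$ be the subgroup of Teichm\"uller lifts. Let $\alpha$ be the character $x\mapsto x^{p-1}$ of $H$, which has order $p+1$. A \emph{weight} is an eigencharacter of $H$. For $i\ge1$ let $\Gamma_i$ be the image of $1+\varpi_D^i\cO_D$ in $K/(1+p\Z_p)$. We identify it with the subgroup of $1+\varpi_D^i\cO_D$ of elements of reduced norm $1$. The quotient $\Gamma_i/\Gamma_{i+1}$ is $\F_q$ for $i$ odd and $\F_q/\F_p$ for $i$ even.

\begin{lemma}\label{lem:group}
\hfill\begin{enumerate}
\item The $p$-th power map sends $\Gamma_i\setminus\Gamma_{i+1}$ onto $\Gamma_{i+2}\setminus\Gamma_{i+3}$.
\item Let $\ell\colon\Gamma_i/\Gamma_{i+1}\to\F_p$ be a non-zero linear form and let $j$ be odd. There are $g\in\Gamma_j$ and $b\in\Gamma_{i+j}\setminus\Gamma_{i+j+1}$ such that $gxg^{-1}x^{-1}\equiv b^{\ell(x)}$ modulo $\Gamma_{i+j+1}$ for all $x\in\Gamma_i$.
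\end{enumerate}
\end{lemma}
\begin{proof}
As $p\ge5$, the exponential identifies $\varpi_D^i\cO_D$ with $1+\varpi_D^i\cO_D$, which gives (1). The commutator of $1+\varpi_D^j[u]$ and $1+\varpi_D^i[v]$ is $1+\varpi_D^{i+j}[u^{p^i}v-v^{p^j}u]$ up to higher terms. For $i$ odd this is a non-degenerate alternating form on $\F_q$. For $i$ even and $u\ne0$ it is an injective function of $v\in\F_q/\F_p$. This gives (2).
\end{proof}

Let $\Lambda=\F[\![\Gamma_1]\!]$. It is an Auslander regular local domain of dimension $3$. We write $\fm$ for its maximal ideal, and $\gr$ always refers to the $\fm$-adic filtration. For $\lambda\in\F_q^\times$ let $b_\lambda\in\Gamma_1$ be the class of $1+\varpi_D[\lambda]$, and put
\[
Y=\sum_\lambda\lambda^{-1}b_\lambda,\qquad Z=\sum_\lambda\lambda^{-p}b_\lambda .
\]
We recall the following from \cite[\S2]{HW1} and \cite[\S2.3]{HW2}. The elements $Y,Z$ generate $\fm$, have weights $\alpha,\alpha^{-1}$, and are exchanged by $\varpi_D$. Their symbols $y,z$ generate $\gr\Lambda$, the only relations being that $h=[y,z]$ is central. We view $\F[y]$ and $\F[z]$ as the quotients of $\gr\Lambda$ by $(h,z)$ and $(h,y)$. From the definitions,
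\begin{equation}\label{eq:b}
b_\lambda-1\equiv-\lambda Y-\lambda^pZ\pmod{\fm^2}.
\end{equation}

Fix $a\in\F_q\setminus\F_p$, let $\gamma\in\Gamma_2\setminus\Gamma_3$ be the class of $1+p[a]$, and put $X=\gamma-1$. Then $\gamma$ commutes with $H$ and is inverted by $\varpi_D$. By Lemma \ref{lem:group}, $\gamma$ is a commutator modulo $\Gamma_3$, and $\Gamma_3\subset1+\fm^p$. So $X\in\fm^2$ and its class in $\fm^2/\fm^3$ is a multiple of $h$.

\subsection{Duality}
Let $\Omega$ be the quotient of $\F[\![K]\!]$ on which the centre $\Z_p^\times$ acts by $\zeta^{-1}$. For an $\Omega$-module $A$, let $A^\sigma$ be its conjugate by $\varpi_D$. Let $\Ind A$ be its induction from $\Q_p^\times K$ to $D^\times$, where $\Q_p^\times$ acts by $\zeta^{-1}$. Thus $\Ind A=A\oplus A^\sigma$ as an $\Omega$-module.

We turn right $\Omega$-modules into left ones by the anti-involution $g\mapsto\zeta(\Nrd g)^{-1}g^{-1}$. Then
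\[
\mathbb D=R\Hom_\Omega(-,\Omega)=R\Hom_\Lambda(-,\Lambda)\otimes(\zeta^{-1}\circ\Nrd)
\]
is an involutive anti-equivalence of the bounded derived category of finitely generated $\Omega$-modules; see \cite{Ven} and \cite{Koh}. If $V$ is finite dimensional, then $\mathbb D(V)=V^\star[-3]$ with $V^\star=V^\vee\otimes(\zeta^{-1}\circ\Nrd)$.

\begin{definition}\label{def:dual}
A finitely generated $\Omega$-module $A$ is Cohen--Macaulay of grade $2$ if $\mathbb D(A)=A^\dagger[-2]$ for a module $A^\dagger$. If $D^\times$ acts on $A$, it acts on $A^\dagger=\Ext^2_\Lambda(A,\Lambda)\otimes(\zeta^{-1}\circ\Nrd)$. An admissible $\F$-representation $\tau$ of $D^\times$ with central character $\zeta$ is essentially self-dual if $\tau^\vee$ is Cohen--Macaulay of grade $2$ and $(\tau^\vee)^\dagger\cong\tau^\vee$.
\end{definition}

Let $\Bil(A,B)$ be the space of continuous bilinear forms $\beta\colon A\times B\to\F$ such that $\beta(gv,gw)=\zeta(\Nrd g)^{-1}\beta(v,w)$ for $g\in K$. Suppose $A$ is Cohen--Macaulay of grade $2$. Then $A$ has projective dimension $2$, so $\Ext^2_\Omega(A,B)=\Ext^2_\Omega(A,\Omega)\otimes_\Omega B$. For $B$ finitely generated and $V$ finite dimensional we get
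\begin{equation}\label{eq:dual}
\begin{aligned}
\Ext^2_\Omega(A,B)^\vee&\cong\Bil(A^\dagger,B),\\
\Ext^1_\Omega(V,A)&\cong\Hom_\Omega(A^\dagger,V^\star)=\Bil(V,A^\dagger),
\end{aligned}
\end{equation}
where the second isomorphism is given by $\mathbb D$.

\section{Scholze's functor}\label{sec:Scholze}

Let $\pi=\pi(\brho)$ be the supersingular representation of $\GL_2(\Q_p)$ attached to $\brho$. We use the following known results.

\begin{theorem}\label{thm:known}
We have $\cS^0(\pi)=\cS^2(\pi)=0$ and $\cS^1(\pi)\cong\brho\boxtimes\JL(\brho)$, where $\JL(\brho)$ and its dual $\bP=\JL(\brho)^\vee$ have the following properties.
\begin{enumerate}
\item The module $\gr\bP$ is isomorphic to \eqref{eq:gr}, compatibly with $H$.
\item $\JL(\brho)$ is essentially self-dual.
\item In the category of smooth $\F$-representations of $D^\times$ with central character $\zeta$, we have $\End(\JL(\brho))=\F$ and $\dim\Ext^1(\JL(\brho),\JL(\brho))=3$.
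\end{enumerate}
\end{theorem}
\begin{proof}
For the vanishing see \cite[Proposition 4.7]{Sch} and \cite[Theorem 1.2]{HW1}. The factorization and (1) are \cite[Theorems 4.19 and 4.20]{HW2}. Part (3) is \cite[Theorem 1.1]{Tang}, and (2) is also established in \cite{Tang}.
\end{proof}

Let $R\cong\cO[\![x_1,x_2,x_3]\!]$ be the universal deformation ring of $\brho$ with determinant $\zeta\varepsilon^{-1}$. Let $\cU$ be a projective envelope of $\pi^\vee$ in the category dual to that of locally admissible representations with central character $\zeta$. By \cite[\S6]{Pas13} we have $\End(\cU)=R$, and $\cU\widehat\otimes_R-$ is an equivalence from compact $R$-modules to the block of $\pi^\vee$. It sends $\F$ to $\pi^\vee$, and a point $x\colon R\to\cO$ to the dual of a lattice in $\Pi(\rho_x)$.

\begin{proposition}\label{prop:L}
The $R[D^\times]$-module $\Shat^1(\cU)$ has a direct summand $L$ which is flat over $R$ and satisfies $L\otimes_R\F\cong\bP$. For each $x\colon R\to\cO$, the module $L\otimes_{R,x}\cO$ is dual to a lattice in $\JL(\rho_x)$. In particular $\JL(\rho_x)\in\Ban(\brho)$.
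\end{proposition}
\begin{proof}
By Theorem \ref{thm:known}, $\Shat^1$ is exact on the block of $\pi^\vee$. Hence $\Shat^1(\cU)\otimes_RN=\Shat^1(\cU\otimes_RN)$ for finitely generated $N$, and $\Shat^1(\cU)$ is flat. Lift a generator of tame inertia to an element $g$ of pro-order prime to $p$. The two eigenvalues of $\brho(g)$ are distinct and lie in $\F$. So $\Shat^1(\cU)$ is the direct sum of two eigenspaces of $g$, and we let $L$ be one of them. Its fibres are computed from the factorizations of $\cS^1(\pi)$ and $\Shat^1(\Pi(\rho_x))$.
\end{proof}

\section{Global arguments}\label{sec:global}

\subsection{Patching}
Put $\overline L=L/\varpi$ and $\overline R=R/\varpi$. For $i=1,2$ let $L(\chi_i)$ be the $\chi_i$-eigenspace of $\overline L/\fm\overline L$. Let $\tau_i$ be the tame cuspidal inertial type attached to the Teichm\"uller lift of $\chi_i^{-1}$.

We need the following description of the tame potentially Barsotti--Tate quotients of $R$ \cite[Theorem 7.2.1]{EGS}. (If necessary we twist by a character congruent to $1$ to match determinants; this does not affect special fibres.) The two Serre weights of $\brho$ are the constituents of one principal series type. The special fibre of its deformation ring is $\F[\![u,v]\!]/(uv)$, with one branch for each weight. Each of the two weights lies in exactly one cuspidal type, which does not contain the other weight. The ring of this type is formally smooth, and its special fibre is the corresponding branch. The rings of the other tame cuspidal types are zero.

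\begin{proposition}\label{prop:patch}
\hfill\begin{enumerate}
\item $\overline L$ is a product of finitely generated projective $\Omega$-modules.
\item The annihilators of $L(\chi_1)$ and $L(\chi_2)$ generate the maximal ideal of $R$.
\end{enumerate}
\end{proposition}
\begin{proof}
Both statements are insensitive to twisting and to enlarging $E$. So we may use the patched modules $M_\infty$ (for $\GL_2(\Q_p)$) and $L_\infty$ (for $D^\times$) of \cite[\S8]{DPS} and \cite[\S4]{LW}, with the rings $S_\infty\to R_\infty$. With the central character fixed, they are finite projective over $S_\infty[\![\GL_2(\Z_p)]\!]$ and $S_\infty[\![K]\!]$ respectively. We have $\Shat^1(M_\infty)\cong L_\infty$ by \cite[Theorem 8.10]{DPS}. At the other places above $p$ we impose one of the two cuspidal types above. Then $R_\infty$ is a power series ring over $R$, of dimension $\dim S_\infty+2$.

By local-global compatibility, $M_\infty$ lies in the block of $\pi^\vee$ and $R\subset R_\infty$ acts through the centre of this block (see \cite[\S4]{CEG}, \cite[\S5]{GN} and \cite[\S7]{PT}). Thus $M_\infty\cong\cU\widehat\otimes_RN$ for a non-zero compact $R$-module $N$. The closed fibre of $M_\infty$ is a finite sum of copies of $\pi^\vee$, so it has Gelfand--Kirillov dimension $1$. By miracle flatness \cite[Proposition A.30]{GN}, $M_\infty$ is flat over $R_\infty$. Hence $N$ is flat over $R$, and so is a product of copies of $R$. It follows that $L$ is a direct summand of $L_\infty$ as an $R[D^\times]$-module. As $L_\infty/\varpi$ is a projective compact $\Omega$-module, we get (1).

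By \cite[Proposition 4.12]{LW}, $R$ acts on $L(\chi_i)$ through the special fibre of the ring of type $\tau_i$. We have $L(\chi_i)\ne0$, and $\tau_1\ne\tau_2$ because $\chi_2\ne\chi_1,\chi_1^p$. So these two special fibres are the two branches of $\F[\![u,v]\!]/(uv)$. This gives (2).
\end{proof}

\begin{corollary}\label{cor:univ}
$L$ is the universal deformation of $\bP$, over commutative rings and with central character $\zeta^{-1}$. In particular, every $\cO$-flat compact lift of $\bP$ with this central character is isomorphic to $L\otimes_{R,x}\cO$ for a unique $x\colon R\to\cO$.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:known}(3), the deformation functor of $\bP$ is pro-represented by a quotient $R'$ of a power series ring over $\cO$ in three variables (see \cite[\S3]{Pas13} and \cite{Tang}). It suffices to show that the map $R'\to R$ given by $L$ is surjective, that is, injective on tangent spaces. Let $x\colon R\to\F[\epsilon]$ be such that $L\otimes_{R,x}\F[\epsilon]$ is the trivial deformation. Then $L(\chi_i)\otimes_{R,x}\F[\epsilon]\cong\F[\epsilon]$, so $x$ kills the annihilator of $L(\chi_i)$ for $i=1,2$. By Proposition \ref{prop:patch}(2), $x$ is the zero tangent vector.
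\end{proof}

\subsection{Locally algebraic vectors}
Write $\brho=\Ind_{G_{\Q_q}}^{G_{\Q_p}}\overline\xi$, and let $\chi_{\rm LT}$ be a Lubin--Tate character of $G_{\Q_q}$. Let $k$ be a positive multiple of $q-1$. Then $\Ind_{G_{\Q_q}}^{G_{\Q_p}}([\overline\xi]\chi_{\rm LT}^k)$ reduces to $\brho$. Since $p$ is odd, it has a twist $\rho_k$, by a character with values in $1+\varpi\cO$, whose determinant is $\zeta\varepsilon^{-1}$. It will be important that all the $\rho_k$ are defined over the same field $E$.

\begin{proposition}\label{prop:lalg}
As a representation of $K$, $\JL(\rho_k)$ contains $\Sym^{k-1}E^2\otimes\theta$ for some character $\theta\colon K\to\cO^\times$.
\end{proposition}
\begin{proof}
A character of $K$ is determined by its restrictions to $H$ and to the centre, so we may enlarge $E$. We may also twist $\rho_k$, by \cite[Lemma 7.4]{DPS}. Choose an imaginary quadratic field with units $\pm1$ in which $p$ and another prime $l\ge5$ are inert. It has an algebraic Hecke character of infinity type $(k,0)$ whose $p$-adic avatar is $[\overline\xi]\chi_{\rm LT}^k$ on inertia at $p$, and whose component at $l$ does not factor through the norm. Indeed the only constraint is the value at $-1$, which can be adjusted at $l$. The induced representation $\varrho$ of $G_\Q$ restricts to a twist of $\rho_k$ at $p$.

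The corresponding newform has weight $k+1$ and is supercuspidal at $p$ and $l$, of depth zero at $p$. By the classical Jacquet--Langlands correspondence it contributes to the cohomology of Shimura curves of discriminant $pl$. So the $\varrho$-eigenspace of their completed $H^1$ contains a twist of $\Sym^{k-1}E^2$ by a character of $K$.

By \cite[Theorem 6.2]{Sch}, this completed $H^1$ is obtained by applying $\cS^1$ to the completed $H^0$ of the definite quaternion algebra of discriminant $l$. After localizing at the reduction of $\varrho$, all irreducible subquotients of the latter space are supersingular \cite[\S7]{PT}. So $\cS^1$ is left exact on its subquotients and commutes with passing to Hecke eigenspaces. By \cite[Theorem 7.1]{PT}, the $\varrho$-eigenspace of the completed $H^0$ is a finite sum of copies of a twist of $\Pi(\rho_k)$. The result follows.
\end{proof}

\section{Local arguments}\label{sec:local}

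\subsection{Elementary modules}\label{ss:elem}
\begin{definition}
A finitely generated $\Omega$-module $A$ is elementary if $\gr A$ is isomorphic to $(\chi_1\oplus\chi_2)\otimes\F[y]$, compatibly with $H$.
\end{definition}

Let $A$ be elementary. Then $A=\F[\![Y]\!]v_1\oplus\F[\![Y]\!]v_2$ with $v_i$ of weight $\chi_i$, and $\fm^nA=Y^nA$. Write $\chi_2=\chi_1\alpha^d$ with $1\le d\le p$. We give the \emph{monomials} the degrees
\[
\deg(Y^nv_1)=n,\qquad\deg(Y^nv_2)=n+d-e .
\]
The degree of a vector is the least degree of a monomial occurring in it. An operator has \emph{order $\ge n$} if it raises degrees by at least $n$. It then has a symbol of degree $n$, which is an endomorphism of $\F[Y]v_1\oplus\F[Y]v_2$. The operator has \emph{exact order $n$} if this symbol is injective.

For $j\in\Z/(p+1)$ let $A_j$ be the space of weight $\chi_1\alpha^j$. The degrees of the monomials of $A_j$ are distinct and form an arithmetic progression of difference $e$. For $0\le j\le p$ it starts at $j$ if $j<d$, and at $j-e$ if $j\ge d$. In particular $v_1$ and $v_2$ are the first monomials of their weights.

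\begin{lemma}\label{lem:order}
Put $\nu_{2n+1}=p^n$ and $\nu_{2n+2}=ep^n$ for $n\ge0$.
\begin{enumerate}
\item $Z$ has order $\ge e-1$.
\item If $b\in\Gamma_i\setminus\Gamma_{i+1}$, then $b-1$ has exact order $\nu_i$. In particular $X$ has exact order $e$.
\item We have $3\le d\le p-2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operator $Z$ preserves each $Y^nA$ and has weight $\alpha^{-1}$. So $ZY^nv_1$ only involves the monomials $Y^{n+k}v_1$ with $k\ge p$ and $Y^{n+k}v_2$ with $k\ge p-d$. Likewise $ZY^nv_2$ only involves $Y^{n+k}v_2$ with $k\ge p$ and $Y^{n+k}v_1$ with $k\ge d-1$. This proves (1). As $e-1\ge2$, elements of $\fm$ have order $\ge1$. By \eqref{eq:b}, if $b\equiv b_\lambda$ modulo $\Gamma_2$, then $b-1$ has symbol $-\lambda Y$. This is (2) for $i=1$.

Since $X\in\fm$ preserves weights, it has order $\ge e$. Let $\bar X$ and $\bar Z$ be the symbols of $X$ and $Z$ of degrees $e$ and $e-1$. With $c=a-a^p\neq0$ we have $b_\lambda\gamma b_\lambda^{-1}\gamma^{-1}=b'^p$ for some $b'\equiv b_{c\lambda}$ modulo $\Gamma_2$. Therefore
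\[
b_\lambda X-Xb_\lambda=(b'-1)^p\gamma b_\lambda
\]
has order $\ge p$ and symbol $-(c\lambda)^pY^p$. Sum over $\lambda$ against $\lambda^{-1}$ and against $\lambda^{-p}$. As $e+1<p=2e-1$, we find
\[
[Y,\bar X]=0,\qquad[\bar Z,\bar X]=c^pY^p.
\]
So $\bar X\ne0$ and $[\bar Z,\bar X^2]=2c^pY^p\bar X\ne0$. Comparing weights and degrees gives
\[
\bar Xv_1=c_1Y^{p+1-d}v_2,\qquad\bar Xv_2=c_2Y^dv_1
\]
with $c_i\in\F$. Then $\bar X^2=c_1c_2Y^{p+1}$, so $c_1c_2\ne0$ and $\bar X$ is injective. An element of $\Gamma_2\setminus\Gamma_3$ is the product of a $p$-th power and of some $\gamma^n$ with $p\nmid n$. Since $p>e$, we get (2) for $i=2$. The general case follows from Lemma \ref{lem:group}(1), because $b^p-1=(b-1)^p$.

Finally $h$ kills $\gr A$, so $XA\subset Y^3A$. Together with $c_1c_2\ne0$ this gives (3).
\end{proof}

\begin{lemma}\label{lem:sub}
Let $A$ and $B$ be elementary and let $A'\subset A$ be a non-zero submodule.
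\begin{enumerate}
\item Each $A_j$ is free of rank one over $\F[\![X]\!]$. We have $A'=\bigoplus_jX^{m_j}A_j$ for integers $m_j$ with $|m_i-m_j|\le2$, and $Y^{p+1}A'=X^2A'$.
\item The $H$-modules $A'/YA'$ and $A/YA$ are isomorphic if and only if all the $m_j$ are equal. For every $m\ge0$, $X^mA$ is an elementary submodule of $A$.
\item A common subquotient of $A$ and $B^\sigma$ is killed by $X^2$. In particular there is no non-zero map between $A$ and $B^\sigma$, in either direction.
\end{enumerate}
\end{lemma}
\begin{proof}
As $X$ has exact order $e$, the space $X^mA_j$ is the closed span of all monomials of $A_j$ but the first $m$. So $A_j$ is free of rank one, and $YX^mA_{j-1}=X^{m+\epsilon_j}A_j$, where $\epsilon_j=\dim(A/YA)_j$. Since $Y$ is injective, $A'$ meets every $A_j$, and so has the stated form. We have
\[
0\le\dim(A'/YA')_j=m_{j-1}+\epsilon_j-m_j,\qquad\textstyle\sum_j\epsilon_j=2 .
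\]
This gives (1) and the first assertion of (2).

The space $XA$ is free over $\F[\![Y]\!]$ on $v_1'=Y^{p+1-d}v_2$ and $v_2'=Y^dv_1$. The vector $v_i'$ has weight $\chi_i$ and degree $\deg v_i+e$. As $Z$ has weight $\alpha^{-1}$ and order $\ge e-1$, the vector $ZY^nv_i'$ only involves monomials $Y^{n+k}v'_j$ with $k\ge\min(p-d,d-1)\ge2$. So $XA$ is an elementary submodule, and (2) follows by induction.

The operator $Z^{p+1}$ preserves weights and has order $\ge4e$. Hence $Z^{p+1}V\subset X^4V$ for any subquotient $V$ of $B$, and $Y^{p+1}V\subset X^4V$ for any subquotient $V$ of $B^\sigma$. If $V$ is also a subquotient of $A$, then $X^2V=Y^{p+1}V\subset X^4V$, so $X^2V=0$. The last assertion holds because $X$ is injective on $A$ and on $B^\sigma$.
\end{proof}

By (1), a non-zero map between elementary modules is injective with finite cokernel. The next lemma is proved for $\bP$, by another method, in \cite{Tang}.

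\begin{lemma}\label{lem:split}
Let $N$ be the dual of an admissible $\F$-representation of $D^\times$ with central character $\zeta$. If $\gr N$ is isomorphic to \eqref{eq:gr}, then $N\cong\Ind A$ for an elementary module $A$, unique up to isomorphism.
\end{lemma}
\begin{proof}
The element $T=Y+Z$ maps $\fm^nN$ bijectively onto $\fm^{n+1}N$. So $u_k=T^{-k}Y^k$ is a linear endomorphism of $N$ which preserves the filtration. On $\gr N$ it induces the projection onto the first summand of \eqref{eq:gr}.

The $p$-th powers of $y$ and $y+z$ are central in $\gr\Lambda$, so $\mathrm{ad}(Y)^p$ and $\mathrm{ad}(T)^p$ send $\fm^n$ into $\fm^{n+p+1}$. Let $k\ge p$ be a power of $p$ and let $w\in\Lambda$. Then $[Y^k,w]=\mathrm{ad}(Y)^kw$ and $[T^k,w]$ lie in $\fm^{k+k/p}$. From
\[
T^k[u_k,w]=[Y^k,w]-[T^k,w]u_k
\]
we get $[u_k,w]N\subset\fm^{k/p}N$. As each $N/\fm^nN$ is finite, a subsequence of these $u_k$ converges, and its limit is $\Lambda$-linear. Average it over $H$ to get $u\in\End_\Omega(N)$. The idempotent $\lim u^{n!}$ induces the same projection on $\gr N$. Thus $N=A\oplus B^\sigma$ with $A,B$ elementary. By Lemma \ref{lem:sub}(3), $\varpi_D$ exchanges the two summands and $A$ is unique.
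\end{proof}

From now on we write $\bP=\Ind P$ with $P$ elementary. Theorem \ref{thm:known}(3) gives $\End_\Omega(P)=\F$.

\subsection{Twisting by a $p$-adic integer}
We abbreviate $A/X^kA$ to $A/X^k$. These modules are finite. So by compactness, two elementary modules $A,B$ are isomorphic as soon as $A/X^k\cong B/X^k$ for all $k$.

\begin{proposition}\label{prop:twist}
To an elementary module $A$ and $s\in\Z_p$ one can attach, functorially in $A$, an elementary module $A(s)$ with the following properties.
\begin{enumerate}
\item $A(m)\cong X^mA$ for $m\in\Z_{\ge0}$, and $A(s)(s')=A(s+s')$.
\item For each $k$ there is $n$, independent of $A$, such that $A(s)/X^k=A(s')/X^k$ whenever $s\equiv s'\pmod{p^n}$.
\item If a submodule of finite codimension of $A$ has a non-zero map to an elementary module $B$, then $A\cong B(n)$ for some $n\in\Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $m\ge0$ let $A(m)$ be the space $A$ on which $g\in K$ acts by $X^{-m}gX^m$. This makes sense and is elementary by Lemma \ref{lem:sub}(2). We have $X^{p^n}=\gamma^{p^n}-1$ and $g\gamma^{p^n}g^{-1}\gamma^{-p^n}\in\Gamma_{2n+3}$. By Lemma \ref{lem:order}(2), the operator
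\[
X^{-p^n}gX^{p^n}-g=X^{-p^n}[g,X^{p^n}]
\]
has order $\ge p^{n+1}-ep^n=(e-1)p^n$. Conjugation by $X$ preserves orders. So the actions of $g$ on $A(m)$ and on $A(m')$ differ by an operator of order $\ge(e-1)p^n$ if $m\equiv m'\pmod{p^n}$. We define $A(s)$ by passing to the limit, and (2) is then clear. By (2), $\gr A(s)$ agrees with some $\gr A(m)$ in any given finite range of degrees, so $A(s)$ is elementary. The action of $X$ on $A(s)$ does not depend on $s$. Hence $A(s)(m)=A(s+m)$ for $m\ge0$, and (1) follows by continuity.

In (3), the map is injective on $X^mA$ for some $m$. The image is an elementary submodule of $B$, so it is $X^{m'}B$ for some $m'$ by Lemma \ref{lem:sub}(2). Thus $A\cong B(m'-m)$.
\end{proof}

\begin{lemma}\label{lem:dualtwist}
An elementary module $A$ is Cohen--Macaulay of grade $2$, and $A^\dagger$ is elementary. We have $P^\dagger\cong P$. For $m\ge0$ and $s\in\Z_p$,
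\[
(A/X^m)^\star\cong A^\dagger(-m)/X^m,\qquad A(s)^\dagger\cong A^\dagger(-s).
\]
\end{lemma}
\begin{proof}
The sequence $(h,z)$ in $\gr\Lambda$ is regular, $h$ is central, and $z$ is central modulo $h$. So $\Ext^i_{\gr\Lambda}(\F[y],\gr\Lambda)$ vanishes for $i\ne2$, and for $i=2$ it is $\F[y]$ up to a shift and a twist. By the usual spectral sequence \cite[Chapter III]{LvO}, $A$ is Cohen--Macaulay and $\gr A^\dagger\cong(\chi_1'\oplus\chi_2')\otimes\F[y]$, with $\chi_1',\chi_2'$ independent of $A$. Taking $A=P$ and using $\bP^\dagger\cong\bP$ gives $\{\chi_1',\chi_2'\}=\{\chi_1,\chi_2\}$. Then $P^\dagger\cong P$ by Lemma \ref{lem:split}.

Applying $\mathbb D$ to $X^mA\subset A$ gives an exact sequence
\[
0\to A^\dagger\to A(m)^\dagger\to(A/X^m)^\star\to0 .
\]
By Lemma \ref{lem:sub}(2) and a count of dimensions, $A^\dagger=X^mA(m)^\dagger$. So $A(m)^\dagger\cong A^\dagger(-m)$, and the first formula follows. Apply it to $A(s)$ and to $A(n)$, where the integer $n\ge0$ is close to $s$. By Proposition \ref{prop:twist}(2),
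\[
A(s)^\dagger(-m)/X^m\cong A^\dagger(-n-m)/X^m\cong A^\dagger(-s-m)/X^m .
\]
Given $k$, take for $m$ a large power of $p$ and reduce modulo $X^k$. We get $A(s)^\dagger/X^k\cong A^\dagger(-s)/X^k$, which proves the second formula.
\end{proof}

\subsection{Faithfulness}
\begin{proposition}\label{prop:faithful}
An elementary module $A$ is a faithful $\Omega$-module.
\end{proposition}
\begin{proof}
We first show that $A$ is faithful over $\Lambda$. Let $w\in\F[\![\Gamma_i]\!]$ kill $A$. View $w$ as a measure, and write $w=\sum_cw_c$ for its decomposition along the cosets $c\in\Gamma_i/\Gamma_{i+1}$. Take $\ell,j,g,b$ as in Lemma \ref{lem:group}(2). In $\F[\Gamma_1/\Gamma_{i+j+1}]$ we have $gwg^{-1}=\sum_cb^{\ell(c)}w_c$. So on $A$,
\[
0=gwg^{-1}-w=(b-1)\sum_c\ell(c)w_c+w',
\]
where $w'$ has order $\ge\min(2\nu_{i+j},\nu_{i+j+1})\ge\frac53\nu_{i+j}$. Since $b-1$ has exact order $\nu_{i+j}$, the element $\sum_c\ell(c)w_c$ has order $\ge\frac23\nu_{i+j}$. Letting $j\to\infty$, we see that it kills $A$. The linear forms generate the algebra of all functions on $\Gamma_i/\Gamma_{i+1}$, so each $w_c$ kills $A$.

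Now let $w\in\Lambda$ kill $A$. By induction on $i$ and translation, the restriction of $w$ to any coset of any $\Gamma_i$ kills $A$, and so lies in $\fm$. Thus $w$ gives measure $0$ to every such coset, and $w=0$.

Suppose the annihilator of $A$ in $\Omega$ is non-zero. Multiplying on both sides by idempotents of $\F[H]$, we find a non-zero $H$-eigenvector $w\in\Lambda$ which kills some $A_j$. After multiplying on the left by a power of $Y$, we may assume that $w$ has trivial weight. For $0\le n\le p$ the element $Y^{p+1-n}wY^n$ has trivial weight and kills $A_{j-n}$. The product of these elements kills $A$. It is non-zero since $\Lambda$ is a domain, a contradiction.
\end{proof}

\subsection{Limits in characteristic zero}
A \emph{lift} of an $\Omega$-module $A$ is a finitely generated $\cO$-flat $\cO[\![K]\!]$-module $M$ with central character $\zeta^{-1}$ and $M/\varpi\cong A$. We say that $M$ has \emph{Casimir eigenvalue} $c$ if $C$ acts by $c$ on the locally analytic vectors of $\Hom^{\rm cont}_\cO(M,E)$.

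\begin{proposition}\label{prop:limit}
Let $A$ be elementary. Let $s_n\to s$ in $\Z_p$ and $c_n\to c$ in $E$. If each $A(s_n)$ has a lift $M_n$ with Casimir eigenvalue $c_n$, then $A(s)$ has a lift with Casimir eigenvalue $c$.
\end{proposition}
\begin{proof}
Put $t=b_1-1$. Each $M_n$ is free of rank $2$ over $\cO[\![t]\!]$, and we identify it with $M=\cO[\![t]\!]^2$. Let $\mathfrak a_k\subset\cO[\![t]\!]$ be the ideal generated by the $\varpi^it^j$ with $3i+j\ge k$. Let $I$ be the augmentation ideal of $\cO[\![\Gamma_1]\!]$, and put $F^k=\sum_{3i+j\ge k}\varpi^iI^j$. We claim that
\begin{equation}\label{eq:uniform}
F^kM_n=\mathfrak a_kM\qquad\text{for all $k$ and $n$}.
\end{equation}
For $b\in\Gamma_3$ we have $b-1\in pI+I^p\subset F^4$. So triple commutators of elements of degree one vanish in the graded ring of $F^\bullet$, which is therefore a quotient of $\F[\overline\varpi]\otimes\gr\Lambda$. The graded module of $F^\bullet M_n$ is generated in degree $0$, and agrees with $\gr A(s_n)$ in degrees $\le2$. So $z$ and $h$ kill its generators. They generate a left ideal which is two-sided, hence they kill the whole module. This module is thus generated in degree $0$ over $\F[\overline\varpi,\overline t]$, and \eqref{eq:uniform} follows by completeness.

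By \eqref{eq:uniform}, all our actions of $K$ preserve $\mathfrak a_kM$. The group $K$ is topologically finitely generated, so it has finitely many continuous actions on each finite module $M/\mathfrak a_kM$. After passing to a subsequence, the action on each $M/\mathfrak a_kM$ is eventually constant. We give $M$ the limit action, which also satisfies $I^kM\subset\mathfrak a_kM$. For each $k$ and large $n$ we have $M/(\varpi,t^k)\cong A(s_n)/\fm^k\cong A(s)/\fm^k$. Hence $M$ is a lift of $A(s)$.

It remains to treat $C$. It is a linear combination of products $\log(g)\log(g')$ with $g,g'\in\Gamma_1$. So in the distribution algebra $C=\sum_ka_kC_k$ with $C_k\in I^k$ and $|a_k|=O(k^2)$. Let $\mathcal R\subset E[\![t]\!]$ be the ring of functions on the open unit disc. Consider any action on $M$ as above with $I^kM\subset\mathfrak a_kM$. For $v\in M$ and $0<r<1$, the Gauss norm of radius $r$ of $C_kv$ is at most $\max(r,|\varpi|^{1/3})^k$. So $Cv:=\sum a_kC_kv$ converges in $\mathcal R^2$, uniformly in the action. We claim that the action has Casimir eigenvalue $c$ if and only if
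\begin{equation}\label{eq:casimir}
Cv=cv\quad\text{in $\mathcal R^2$, for all $v\in M$}.
\end{equation}
A locally analytic vector $\phi\colon M\to E$ is in particular locally analytic for $b_1^{\Z_p}$. By Amice's theorem it extends continuously to $\mathcal R^2$. As $C$ is fixed by the antipode, $(C\phi)(v)=\phi(Cv)$. So \eqref{eq:casimir} is sufficient. Conversely, let $\phi$ be the coefficient of $t^j$ in one coordinate. Then $|\phi(I^kM)|\le|\varpi|^{(k-j)/3}$, so $\phi$ is locally analytic, again by Amice's theorem. These functionals separate the points of $\mathcal R^2$, so \eqref{eq:casimir} is necessary. By uniform convergence, \eqref{eq:casimir} passes from the $(M_n,c_n)$ to $(M,c)$.
\end{proof}

\section{Main result}\label{sec:main}

\begin{lemma}\label{lem:pairing}
Let $A$ be elementary. If $\Bil(A,\bP)$ is infinite dimensional, then $A\cong P(s)$ for some $s\in\Z_p$.
\end{lemma}
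\begin{proof}
Let $\beta\in\Bil(A,P)$, and let $V$ be the quotient of $A$ by the left kernel of $\beta$. By continuity $\beta$ vanishes on $A\times X^mP$ for some $m$. By Lemma \ref{lem:dualtwist}, $V$ embeds in $(P/X^m)^\star\cong P(-m)/X^m$. In the same way, a form in $\Bil(A,P^\sigma)$ gives a common subquotient of $A$ and $P(-m)^\sigma$, so it factors through $A/X^2$ by Lemma \ref{lem:sub}(3). For each $k$, the forms on $A\times\bP$ which factor through $A/X^k$ make up a finite dimensional space. So the hypothesis implies that there are forms $\beta\in\Bil(A,P)$ for which $\dim V$ is arbitrarily large.

Fix $k\ge2$ and choose $\beta$ with $\dim V\ge(p+1)(k+2)$. By Lemma \ref{lem:sub}(1), every weight space of $V$ has dimension $\ge k$. Let $B\subset P(-m)$ be the inverse image of $V$. The weight spaces of $A$ and $B$ are free of rank one over $\F[\![X]\!]$. So the kernels of $A\to V$ and $B\to V$ lie in $X^kA$ and $X^kB$, which lie in $YA$ and $YB$. Hence $B/YB\cong V/YV\cong A/YA$. By Lemma \ref{lem:sub}(2), $B\cong P(n_k)$ for some $n_k\in\Z$, and
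\[
A/X^k\cong V/X^k\cong P(n_k)/X^k .
\]
Let $s\in\Z_p$ be a limit point of the sequence $(n_k)$. Proposition \ref{prop:twist}(2) gives $A/X^k\cong P(s)/X^k$ for all $k$, so $A\cong P(s)$.
\end{proof}

\begin{lemma}\label{lem:euler}
Let $A$ be elementary, and suppose that $\Ext^2_\Omega(A,\bP)$ is finite dimensional. Then so are all the $\Ext^i_\Omega(A,\bP)$, and $\sum_i(-1)^i\dim\Ext^i_\Omega(A,\bP)>0$.
\end{lemma}
\begin{proof}
Let $Q_\bullet$ be a resolution of $A$ of length $2$ by finitely generated projective modules. By Proposition \ref{prop:patch}(1) and Lemma \ref{lem:dualtwist}, $\Ext^i_\Omega(A,\overline L)=0$ for $i\ne2$. So $\Hom_\Omega(Q_\bullet,\overline L)$ is a flat resolution of the compact $\overline R$-module $\cE=\Ext^2_\Omega(A,\overline L)$. Therefore
\[
\Tor_i^{\overline R}(\cE,\F)\cong\Ext^{2-i}_\Omega(A,\bP).
\]
By Nakayama's lemma $\cE$ is finitely generated. So all these spaces are finite dimensional, and the alternating sum is the rank of $\cE$ over the regular local ring $\overline R$. We must show that no non-zero $f\in\overline R$ kills $\cE$.

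Write $\overline L=\prod_i\Omega e_i$ with idempotents $e_i$. By flatness, $f$ is a non-zero continuous endomorphism of $\overline L$. So one of its components $\Omega e_i\to\Omega e_j$ is right multiplication by a non-zero $w\in e_i\Omega e_j$. View $A^\dagger=\Ext^2_\Omega(A,\Omega)$ as a right module. Then $\cE=\prod_iA^\dagger e_i$, and the corresponding component of $f$ is right multiplication by $w$. It is non-zero by Proposition \ref{prop:faithful} applied to $A^\dagger$.
\end{proof}

\begin{theorem}\label{thm:modp}
Every elementary module is isomorphic to $P(s)$ for a unique $s\in\Z_p$, and $P(s)^\dagger\cong P(-s)$.
\end{theorem}
\begin{proof}
The last assertion follows from Lemma \ref{lem:dualtwist}. Suppose that $A$ is elementary and is not of the form $P(s)$. Then the same is true of $A^\dagger$. By Lemma \ref{lem:pairing}, $\Bil(A,\bP)$ and $\Bil(A^\dagger,\bP)$ are finite dimensional.

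Let $A'\subset A$ be a submodule of finite codimension. We have $\Hom_\Omega(A',\bP)=0$ by Proposition \ref{prop:twist}(3) and Lemma \ref{lem:sub}(3). So $\Ext^1_\Omega(A/A',\bP)$ injects into $\Ext^1_\Omega(A,\bP)$. By \eqref{eq:dual} and $\bP^\dagger\cong\bP$, the former space is $\Bil(A/A',\bP)$. Taking $A'$ small, we get
\[
\dim\Bil(A,\bP)\le\dim\Ext^1_\Omega(A,\bP)<\dim\Ext^2_\Omega(A,\bP)=\dim\Bil(A^\dagger,\bP).
\]
Here the equality is \eqref{eq:dual}, and the strict inequality is Lemma \ref{lem:euler} together with $\Hom_\Omega(A,\bP)=0$. Exchanging $A$ and $A^\dagger$ gives the opposite strict inequality, a contradiction.

By Proposition \ref{prop:twist}, the set of $s$ with $P(s)\cong P$ is a closed subgroup of $\Z_p$. If it were non-zero, it would contain an integer $m>0$. Then $P\cong X^mP\subsetneq P$, contradicting $\End_\Omega(P)=\F$. This proves uniqueness.
\end{proof}

\begin{lemma}\label{lem:lattice}
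For $\Pi\in\Ban(\brho)$, the lattice $\Theta$ in the definition of $\Ban(\brho)$ is unique up to scaling.
\end{lemma}
\begin{proof}
Let $M,M'$ be the duals of two such lattices, scaled so that $M'\subset M$ and $M'\not\subset\varpi M$. By Lemmas \ref{lem:split} and \ref{lem:sub}(3), the map $M'/\varpi\to M/\varpi$ is induced from a non-zero map of elementary modules, so it is injective. Hence $M/M'$ has no $\varpi$-torsion. As it is killed by a power of $\varpi$, it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro-1}]
By Lemmas \ref{lem:lattice} and \ref{lem:split} and Theorem \ref{thm:modp}, there is a unique $s(\Pi)\in\Z_p$ such that
\[
\overline\Pi^\vee\cong\Ind P(s(\Pi)).
\]
This gives the last assertion. As $(\Ind P(s))^\dagger\cong\Ind P(-s)$, conditions (2) and (3) are equivalent. Condition (3) says that the dual of $\Theta$ is a lift of $\bP$. By Proposition \ref{prop:L} and Corollary \ref{cor:univ} this is equivalent to (1), and with Lemma \ref{lem:lattice} they also give the uniqueness of $\rho$. The surjectivity of $s$ is part of Theorem \ref{thm:intro-2}, which we prove next.
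\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro-2}]
Let $m$ be a positive multiple of $p-1$ and put $k=(p+1)m$. We first show that $P(m)$ has a lift with Casimir eigenvalue $k^2-1$. Let $N$ be the fibre of $L$ at $\rho_k$, and let $\eta$ be the unramified quadratic character. As $\rho_k\otimes\eta\cong\rho_k$, Lemma \ref{lem:lattice} and \cite[Lemma 7.4]{DPS} give a $K$-linear automorphism $u$ of $N$ which anticommutes with $\varpi_D$. Modulo $\varpi$ it acts on $P$ and $P^\sigma$ by opposite scalars. We have $u^2\in\End_{D^\times}(N)=\cO$, so we may rescale to get $u^2=1$. Thus $N=N^+\oplus\varpi_DN^+$, where $N^+$ is a lift of $P$.

By Proposition \ref{prop:lalg}, after conjugating $\theta$ if necessary, $N^+$ maps onto a lattice in the dual of $\Sym^{k-1}E^2\otimes\theta$. Let $M_m$ be the kernel. Each of the $p+1$ weights $\chi_1\alpha^j$ occurs exactly $m$ times in this lattice. So $M_m/\varpi$ is a submodule of $P$ of codimension $m$ in each weight, that is,
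\[
M_m/\varpi=X^mP\cong P(m).
\]
The locally analytic vectors of $\JL(\rho_k)$ have an infinitesimal character \cite[Theorem 1.1]{DPS}, and $C$ must act by $k^2-1$. Taking locally analytic vectors is exact \cite[Theorem 7.1]{ST}, so $M_m$ has Casimir eigenvalue $k^2-1$.

These integers $m$ are dense in $\Z_p$. By Proposition \ref{prop:limit}, each $P(s)$ has a lift $M_s$ with Casimir eigenvalue $(p+1)^2s^2-1$. We put
\[
\Pi_s=\Hom_\cO^{\rm cont}(\Ind M_s,E).
\]
It belongs to $\Ban(\brho)$ and has exponent $s$.

(1) Suppose $(p+1)s\notin\Z$. Then the Casimir eigenvalue is not that of a finite dimensional representation. So $\Pi_s$ has no non-zero finite dimensional subquotient, even over an open subgroup. Let $M'\subset M_s$ be a non-zero submodule with $\cO$-flat quotient. By Lemma \ref{lem:sub}(1), $M'/\varpi$ has finite codimension in $P(s)$. So $M_s/M'$ has finite rank, and is therefore zero. Thus $\Pi_s|_K$ is the sum of two irreducible representations exchanged by $\varpi_D$. They are not isomorphic, by Lemma \ref{lem:sub}(3). Hence $\Pi_s$ is irreducible, and the same argument applies after any finite extension of $E$.

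(2) We first show that, for a suitable choice of lattices, the $\JL(\rho')$ have only countably many reductions. There are countably many fields $E'$, so fix one, with uniformizer $\varpi'$. Let $\Xi$ be the dual of a lattice in $\Pi(\rho')$ and put $N=\Shat^1(\Xi)$. The torsion of $N$ is bounded, so the reduction of its torsion-free quotient is $\varpi'^{\,n-1}N/\varpi'^{\,n}N$ for large $n$. There is an exact sequence
\[
0\to N/\varpi'^{\,n}\to\Shat^1(\Xi/\varpi'^{\,n})\to\Shat^0(\Xi)[\varpi'^{\,n}]\to0 .
\]
The dual of $\Xi/\varpi'^{\,n}$ has finite length \cite{Pas13}. So the last term is finite, by \cite[Proposition 4.7]{Sch}. Smooth representations of $\GL_2(\Q_p)$ of finite length with a central character are finitely presented, so there are countably many possibilities for the middle term. Each has countably many submodules of finite index. This proves the assertion.

Let $\mathcal Q_i$ be the quotient of the category of finitely generated $\F[\![\Gamma_i]\!]$-modules of Gelfand--Kirillov dimension $\le1$ by the finite modules. Its objects have finite length, by additivity of multiplicities. By \cite[Theorems 1.1 and 1.5]{DPS} the reductions above lie in $\mathcal Q_i$. Their simple constituents form a countable set $\Sigma_i$, stable under $\sigma$.

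Suppose that $(p+1)s\notin\Z$ and that (2) fails for $s$. Choose $i$ with $\Gamma_i\subset U$. The common subquotient is infinite dimensional. The constituents in $\mathcal Q_i$ of its reduction do not depend on the lattice, and the reduction of $W|_{\Gamma_i}$ is unipotent. So $P(s)$ has a constituent $S\in\Sigma_i$. Now induce from $\Gamma_i$ to $K/(1+p\Z_p)$, still working modulo finite modules. The induction of $P(s)|_{\Gamma_i}$ is a successive extension of twists $P(s)\otimes\chi$ by characters of $H$, and these are simple by Lemma \ref{lem:sub}(1). So some $P(s)\otimes\chi$ is one of the finitely many constituents of the induction of $S$. By Proposition \ref{prop:twist}(3) and Theorem \ref{thm:modp}, the class of $P(s)$ modulo finite modules determines $s$ modulo $\Z$. Since there are countably many triples $(i,S,\chi)$, there are countably many such $s$.
\end{proof}

\end{document}
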